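\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\b}{{\rm b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{{\rm ev}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{A sharp strong comparison principle in metric measure spaces and the splitting theorem beyond the Hilbertian case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider doubling spaces with a Poincar\'e inequality whose cotangent norms are $2$-uniformly smooth and have modulus of convexity $s^2\omega(s)$. We show that the strong comparison principle for the nonlinear Laplacian holds on all of them if and only if $\int_0^1\sqrt{\omega(s)}\,\d s/s=\infty$. Under this condition the Busemann functions of a line in a $CD(0,N)$ space are harmonic, and a non-branching space splits as a topological measure space. We obtain the same splitting with no convexity assumption when $N\le3$, and with no assumption on the norms when the line joins two ends. In high dimension no positive power of $s$ is allowed as $\omega$.
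\end{abstract}

\tableofcontents

\section{Introduction}

A comparison principle is called strong when it forces two ordered solutions which touch at a point to coincide. For a linear operator this is the strong maximum principle, applied to the difference. The Laplacian of a metric measure space, as defined in \cite{G1,GM}, is nonlinear unless the space is infinitesimally Hilbertian, and then the two principles are different statements. The maximum principle holds on every complete doubling space with a Poincar\'e inequality \cite{BB}. The comparison principle, which can be written as
\begin{equation}\label{eq:scp}
\mathbf\Delta g_1\le0,\quad\mathbf\Delta g_2\le0,\quad g_1+g_2\text{ has a minimum}\qquad\Rightarrow\qquad g_1+g_2\text{ is constant},
\end{equation}
is known on smooth Finsler manifolds \cite{GS}. Its non-smooth version is the problem left open at the end of the paper of Gigli and Mondino \cite{GM}.

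The problem comes from the Cheeger--Gromoll splitting theorem \cite{CG}. The Busemann functions $\b^\pm$ of a line in a $CD(0,N)$ space satisfy the hypotheses of \eqref{eq:scp}, and the conclusion makes them harmonic. For infinitesimally Hilbertian spaces this step was taken in \cite{GM}. It led to the isometric splitting of Gigli \cite{G2}, and Cavalletti and Mondino \cite{CM} later split non-branching infinitesimally Hilbertian $MCP(0,N)$ spaces as topological measure spaces. Without the Hilbertian assumption an isometric splitting is ruled out by normed spaces. Ohta \cite{O2} proved a measure preserving diffeomorphic splitting for smooth Finsler manifolds and asked what remains of it on $CD(0,N)$ spaces. The branching examples of Ketterer--Rajala \cite{KR} and Magnabosco \cite{Ma} show that some hypothesis is needed.

\bigskip

The aim of this paper is to find the exact amount of convexity that \eqref{eq:scp} requires. A model computation shows what to expect. Take the plane with coordinates $(t,c)$ and a dual norm whose square behaves like $\xi^2+p^2\omega(|p|)$ near $\d t$. For $g_1=t+u$ and $g_2=-t$ the hypothesis of \eqref{eq:scp} is roughly $u_{tt}+\omega(|u_c|)u_{cc}\le0$. If $u=a(c)\cos t$, this allows $a'\approx a/\sqrt{\omega(a)}$. Such a profile can reach zero in a finite distance unless
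\begin{equation}\label{eq:dini}
\int_0^1\sqrt{\omega(s)}\,\frac{\d s}s=\infty.
\end{equation}
Our main result, Theorem \ref{thm:main}, says that this is the only obstruction. Among spaces with $2$-uniformly smooth cotangent norms and modulus of convexity $s^2\omega(s)$, condition \eqref{eq:dini} is necessary and sufficient for \eqref{eq:scp}. No curvature bound is involved, and the functions need only be continuous. The case of constant $\omega$ is uniformly elliptic and within the reach of the De Giorgi--Moser theory. The new range is the degenerate one, which extends to $\omega(s)=\log^{-2}(2/s)$ and beyond.

Condition \eqref{eq:dini} resembles the one of V\'azquez \cite{Va} for equations with absorption, and its square root is the one in the Harnack constant of Bombieri and Giusti \cite{BG}. The proof combines Moser's logarithmic test function with an iteration on shrinking balls in the manner of Kilpel\"ainen and Mal\'y \cite{KM}.

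In Section \ref{se:appl} we turn to $CD(0,N)$ spaces containing a line.
\begin{itemize}
\item[1)] Under \eqref{eq:dini} the Busemann functions are harmonic and every point lies on a parallel line. If the space is non-branching, it is a product $Y\times\R$ as a topological measure space. See Theorem \ref{thm:split}.
\item[2)] The same conclusions can hold when \eqref{eq:scp} fails. We prove them with no convexity assumption when the volume growth is at most cubic, in particular for $N\le3$. The dimension $3$ enters through a logarithmic cut-off in the two directions transversal to the line, much as in Ambrosio--Cabr\'e \cite{AC}. We also prove them for arbitrary norms when the line joins two ends. Hence every $CD(0,N)$ space has at most two ends.
\item[3)] On the scale of powers, the hypothesis in 1) is sharp for the splitting itself. For each $\eps>0$ it cannot be replaced by $\omega(s)=s^\eps$, even on a manifold with a smooth measure. See Theorem \ref{thm:example}.
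\end{itemize}
Two questions are not settled here. We do not know whether \eqref{eq:dini} is necessary in 1) for moduli which decay more slowly than every power. Nor do we know whether the bound $N\le3$ in 2) is optimal, since the example in 3) has large dimension.

\section{Preliminaries}
\subsection{Metric measure spaces and minimizers}

A \emph{PI space} is a complete metric space $(X,\sfd)$ with a doubling measure $\mm$, positive and finite on balls, which supports a weak $(1,2)$-Poincar\'e inequality with some dilation $\lambda\ge1$. We write $|Df|$ for the minimal weak upper gradient, and $f_B$ for the mean of $f$ on $B$. By \cite{Ch}, for Lipschitz $f$ the function $|Df|$ is a.e.\ equal to the local Lipschitz constant.

A function $g\in W^{1,2}_{loc}(\Omega)$ is a \emph{superminimizer} on the open set $\Omega$ if $\int_{{\rm supp}f}|Dg|^2\,\d\mm\le\int_{{\rm supp}f}|D(g+f)|^2\,\d\mm$ for all Lipschitz $f\ge0$ with compact support in $\Omega$. It is a \emph{minimizer}, or \emph{harmonic}, if $g$ and $-g$ are both superminimizers. We use the following facts from \cite[Chapters 4, 7, 8]{BB}.
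\begin{itemize}
\item[(P1)] $X$ is proper and locally connected. There are $\kappa>1$ and $C$ such that $\big((|f|^{2\kappa})_B\big)^{1/\kappa}\le C\,(r^2|Df|^2+f^2)_B$ for every ball $B$ of radius $r$ and every $f\in W^{1,2}(X)$ vanishing outside $B$.
\item[(P2)] Minimizers are locally H\"older continuous and satisfy the Caccioppoli inequality. Hence, for some $\alpha>0$, $r^2(|Dg|^2)_{B_r(x_0)}=O(r^{2\alpha})$ as $r\downarrow0$.
\item[(P3)] Let $U$ be bounded and open with $\mm(X\setminus U)>0$, and let $g$ be of class $W^{1,2}$ near $\overline U$. There is a unique minimizer $h$ on $U$ with $h-g\in W^{1,2}_0(U)$. It depends monotonically on $g$, and $h\le g$ if $g$ is a superminimizer.
\end{itemize}

\subsection{Smoothness and convexity of the cotangent norms}

For Sobolev functions $f,g$ put
\[
\Sigma(f,g):=\tfrac12|D(g+f)|^2+\tfrac12|D(g-f)|^2-|Dg|^2.
\]
A \emph{modulus} is a non-decreasing $\omega:[0,1]\to[0,1]$ which is positive on $(0,1]$. We read $0/0$ as $0$.

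\begin{definition}[$2$-smooth and $\omega$-convex spaces]
A PI space is \emph{$2$-smooth}, respectively \emph{$\omega$-convex}, if there is $L$ such that for all Lipschitz $f,g$ it holds $\mm$-a.e.
\begin{equation}\label{eq:round}
\Sigma(f,g)\le L|Df|^2,\qquad\text{respectively}\qquad\Sigma(f,g)\ge\frac1L\,\omega\Big(\frac{|Df|}{|Df|+|Dg|}\Big)|Df|^2.
\end{equation}
\end{definition}

Infinitesimally Hilbertian spaces are those with $\Sigma(f,g)=|Df|^2$. A Sobolev function agrees with a Lipschitz one outside a set of small measure, so by locality \eqref{eq:round} extends to $W^{1,2}_{loc}$.

A $2$-smooth space is infinitesimally strictly convex, which means that
\[
Df(\nabla g):=\lim_{\eps\to0}\frac{|D(g+\eps f)|^2-|Dg|^2}{2\eps}
\]
exists a.e. By \cite[Section 2.3]{GM} this object is local, linear in $f$ and odd in $g$, and it satisfies the chain and Leibniz rules in $f$. Moreover $|Df(\nabla g)|\le|Df||Dg|$ and $Dg(\nabla g)=|Dg|^2$. By \cite[Section 4]{GM}, $g$ is a superminimizer if and only if $\mathbf\Delta g\le0$, that is
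\begin{equation}\label{eq:pde}
\int Df(\nabla g)\,\d\mm\ge0\qquad\text{for all }f\ge0\text{ in }W^{1,2}\text{ with compact support in }\Omega.
\end{equation}

\subsection{$CD(0,N)$ spaces}

We use the definition of \cite{LV,St}, with $N<\infty$ and ${\rm supp}\,\mm=X$. Such a space is a geodesic PI space with $\mm(B_R(o))=O(R^N)$ as $R\to\infty$, see \cite{St,R1}. It has the measure contraction property \cite{R2}: for every $o\in X$ and every ball $B$ there is a measure $\pi$ on the constant speed geodesics $[0,1]\to X$ ending at $o$ such that
\begin{equation}\label{eq:mcp}
(\ev_0)_\sharp\pi=\mm|_B,\qquad(\ev_s)_\sharp\pi\le(1-s)^{-N}\mm\quad\text{for }s<1.
\end{equation}
Here $\ev_s$ is the evaluation at time $s$. The space is \emph{non-branching} if two geodesics which agree on a non-trivial interval agree wherever both are defined.

\section{The object $J(f)$}
\subsection{Definition and basic inequalities}

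Let $X$ be $2$-smooth and $g_1,g_2\in W^{1,2}_{loc}(\Omega)$. We put
\[
e:=g_1+g_2,\qquad G:=|Dg_1|+|Dg_2|,\qquad J(f):=Df(\nabla g_1)+Df(\nabla g_2).
\]
The quantity $J(f)$ replaces $Df(\nabla e)$, to which it reduces in the Hilbertian case. It obeys the same calculus rules in $f$. The first inequality below is a pointwise form of the Baillon--Haddad theorem \cite{BH}.

\begin{lemma}[Structure inequalities]
It holds $\mm$-a.e.
\begin{equation}\label{eq:coco}
J(e)\ge0,\qquad J(f)^2\le4L\,J(e)|Df|^2.
\end{equation}
If $X$ is also $\omega$-convex, then
\begin{equation}\label{eq:coer}
J(e)\ge\frac1{2L}\,\omega\Big(\frac{|De|}{2G}\Big)|De|^2.
\end{equation}
\end{lemma}
\begin{proof}
Put $\Phi(g):=|Dg|^2/2$ and $h:=-g_2$, so that $e=g_1-h$ and $J(f)=Df(\nabla g_1)-Df(\nabla h)$. Convexity gives $\Phi(g+f)\ge\Phi(g)+Df(\nabla g)$. Using this for $-f$ together with $2$-smoothness, we get $\Phi(g+f)\le\Phi(g)+Df(\nabla g)+L|Df|^2$. Therefore
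\[
\Phi(g_1)+D(f-e)(\nabla g_1)\le\Phi(h+f)\le\Phi(h)+Df(\nabla h)+L|Df|^2.
\]
Since $\Phi(h)\le\Phi(g_1)-De(\nabla h)$, it follows that $J(f)\le J(e)+L|Df|^2$. Replacing $f$ by its rational multiples gives \eqref{eq:coco}.

For \eqref{eq:coer} take $g=(g_1+h)/2$ and $f=e/2$. Then $|Df|+|Dg|\le G$, and convexity gives $\Sigma(f,g)=\Phi(g_1)+\Phi(h)-2\Phi(g)\le J(e)/2$.
\end{proof}

\subsection{A family of norms}

Both our examples are built on the following norms. Let $\mu_0>0$ be a small absolute constant. Let $\psi:(0,2]\to(0,2]$ be smooth and non-decreasing, with $\psi(0+)=0$ and
\begin{equation}\label{eq:slow}
|s^i\psi^{(i)}(s)|\le\mu_0\psi(s),\qquad i=1,2,3.
\end{equation}
For $\zeta=(\xi,p)$ in a product of two Euclidean spaces and $\eta\in[0,\mu_0]$ define
\begin{equation}\label{eq:H}
H(\eta,\zeta):=\tfrac12|\xi|^2+\tfrac12Q\,\psi(s),\qquad Q:=|p|^2-\eta|\zeta|^2,\qquad s:=\frac{|p|^2}{|\zeta|^2}+\eta.
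\end{equation}
At a given point we abbreviate $\psi=\psi(s)$, and we measure covectors $\zeta'=(\xi',p')$ by $|\zeta'|_\psi^2:=|\xi'|^2+\psi|p'|^2$. Vectors and multilinear forms carry the induced norms. Derivatives of $H$ in $\zeta$ are denoted by $D$, and derivatives in $\eta$ by subscripts.

\begin{lemma}[Estimates for $H$]\label{le:H}
If $\mu_0$ is small enough, the following hold, with $C$ absolute. In i) and ii) we assume $|\zeta|=1$ and $s>0$.
\begin{itemize}
\item[i)] $|D^i\partial_\eta^l(Q\psi)|_\psi\le C(s\psi)^{1-i/2}s^{-l}$ for $i+l\le3$. The bound improves by a factor $s\psi$ if two of the arguments have $p'=0$.
\item[ii)] $\frac12|\zeta'|_\psi^2\le D^2H(\zeta',\zeta')\le2|\zeta'|_\psi^2$ and $-\psi\le H_\eta\le-\psi/4$.
\item[iii)] $\sqrt{2H(\eta,\cdot)}$ is a strictly convex norm, equivalent to $|\cdot|$ uniformly in $\eta$. It satisfies both inequalities \eqref{eq:round} with $\omega(r)=\psi(r^2)/2$ and $L=L(\psi)$.
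\end{itemize}
\end{lemma}
\begin{proof}
Put ${\sf n}(\zeta'):=|\xi'|+|p'|/\sqrt s$. Say that a function has order $\beta$ if its derivative $D^i\partial^l_\eta$ along $\zeta_1,\dots,\zeta_i$ is bounded by $C\beta s^{-l}{\sf n}(\zeta_1)\cdots{\sf n}(\zeta_i)$ for $i+l\le3$. Orders multiply. The functions $|p|^2$ and $\eta$ have order $s$, and $|\zeta|^{\pm2}$ have order $1$. So $s$ and $Q$ have order $s$. By \eqref{eq:slow}, $\psi(s)$ has order $\psi$, and the bounds for its derivatives carry an extra factor $\mu_0$. Now i) follows, because ${\sf n}(\zeta')\le C|\zeta'|_\psi/\sqrt{s\psi}$ in general and ${\sf n}(\zeta')=|\zeta'|_\psi$ if $p'=0$.

For ii) write $2H_\eta=-\psi+Q\psi'$, where $|Q|\le s$, and
\[
D^2H(\zeta',\zeta')=|\zeta'|_\psi^2-\eta\psi|\zeta'|^2+DQ(\zeta')D\psi(\zeta')+\tfrac12QD^2\psi(\zeta',\zeta').
\]
The last three terms are at most $C\mu_0|\zeta'|^2_\psi$ in absolute value.

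By ii), $H(\eta,\cdot)$ is $C^{1,1}$ and convex, and $2H=D^2H(\zeta,\zeta)$ is comparable with $|\zeta|^2$. The second difference in \eqref{eq:round} equals $\int_{-1}^1(1-|\tau|)D^2H_{\zeta+\tau\zeta'}(\zeta',\zeta')\,\d\tau$, which gives the upper bound. The lower bound is clear if $|p'|\le|\xi'|$. Otherwise put $r:=|\zeta'|/(|\zeta|+|\zeta'|)$ and keep only those $\tau$ with $\frac14\le|\tau|\le\frac12$ and $\tau\langle p,p'\rangle\ge0$. For them $s\ge r^2/32$. We conclude because $\psi(\theta s)\ge\theta^{\mu_0}\psi(s)$ for $\theta\le1$.
\end{proof}

\section{The strong comparison principle}

\begin{theorem}[Sharp condition for strong comparison]\label{thm:main}
Let $\omega$ be a modulus. Then the following are equivalent:
\begin{itemize}
\item[i)] $\int_0^1\sqrt{\omega(s)}\,\d s/s=\infty$.
\item[ii)] Let $X$ be a $2$-smooth and $\omega$-convex PI space, $\Omega\subset X$ open and connected, and $g_1,g_2$ continuous superminimizers on $\Omega$. If $g_1+g_2$ has a minimum, then it is constant.
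\item[iii)] The statement in ii) holds whenever $X$ is a normed plane with the Lebesgue measure and $g_1,g_2$ are minimizers.
\end{itemize}
\end{theorem}
\begin{proof}
The implication (ii)$\Rightarrow$(iii) is obvious.

\medskip\noindent$\mathbf{(i)\Rightarrow(ii)}$. We may assume that $\min e=0$.

\emph{Step 1: a Caccioppoli inequality.} Suppose first that $g_1,g_2$ are minimizers. Let $e(x_0)=0$, and let $B_0=B_r(x_0)$ be so small that $2\lambda B_0$ has compact closure in $\Omega$ and $e\le1/2$ on it. It is enough to show that $e=0$ on $B_0$, so assume the contrary. For $\eps\in(0,1/2)$ put
\[
e_\eps:=e+\eps,\qquad v:=\Theta(e_\eps),\qquad\Theta(s):=\int_s^1\sqrt{\omega(\tau^2)}\,\frac{\d\tau}\tau.
\]
By i), $v(x_0)\to\infty$ as $\eps\downarrow0$. We shall bound $v(x_0)$ independently of $\eps$, and all constants below are independent of $\eps$.

We have $|Dv|^2=\omega(e_\eps^2)|De|^2/e_\eps^2$, and $e_\eps\le\exp(-v)$ because $\omega\le1$. Where $|De|\ge2Ge_\eps^2$ we use \eqref{eq:coer}, and elsewhere we use $\omega\le1$. This gives
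\begin{equation}\label{eq:Dv}
|Dv|^2\le2L\frac{J(e)}{e_\eps^2}+4G^2\exp(-2v).
\end{equation}
Let $\chi\ge0$ be Lipschitz with compact support in $2\lambda B_0$, and let $\phi:\R\to[0,1]$ be Lipschitz and non-decreasing. Apply \eqref{eq:pde} to $g_1$ and $g_2$ with $f=\chi^2\phi(v)/e_\eps$. The function $\phi\circ\Theta$ is non-increasing, so by \eqref{eq:coco}
\[
\int\chi^2\phi(v)\frac{J(e)}{e_\eps^2}\,\d\mm\le2\int\chi\phi(v)\frac{J(\chi)}{e_\eps}\,\d\mm\le4\sqrt L\int\phi(v)\,\chi\frac{\sqrt{J(e)}}{e_\eps}\,|D\chi|\,\d\mm.
\]
Hence the left hand side is at most $16L\int\phi(v)|D\chi|^2\,\d\mm$. Let $\phi$ increase to the indicator of $(k,\infty)$ and use \eqref{eq:Dv}. For every $k\in\R$ we obtain
\begin{equation}\label{eq:cacc}
\int_{\{v>k\}}\chi^2|Dv|^2\,\d\mm\le C\int_{\{v>k\}}|D\chi|^2+\exp(-2k)\chi^2G^2\,\d\mm.
\end{equation}
With $k=-1$ this bounds $|Dv|$ in $L^2(\lambda B_0)$. Also, $v$ is bounded on a fixed ball in $B_0$ on which $e$ is bounded away from zero. So the Poincar\'e inequality gives $v_{B_0}\le C$.

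\emph{Step 2: iteration.} Let $B_i:=2^{-i}B_0$. With $\kappa,\alpha$ from (P1) and (P2) and with $k_0\ge0$ to be chosen, put
\[
\delta_i:=2^{-\alpha i(1-1/\kappa)},\qquad k_{i+1}:=k_i+\delta_i,\qquad\theta_i:=\frac{\mm(B_i\cap\{v>k_i\})}{\mm(B_i)}.
\]
Take a cut-off $\chi$ between $B_{i+1}$ and $B_i$, and apply (P1) to $\chi\min\{(v-k_i)_+,1\}$. By doubling, \eqref{eq:cacc} and (P2),
\[
\delta_i^2\,\theta_{i+1}^{1/\kappa}\le C_1\big(\theta_i+\exp(-2k_0)2^{-2\alpha i}\big),
\]
with $C_1$ independent of $i$ and $k_0$. Fix $\vartheta\in(0,1)$ with $(2C_1\vartheta)^\kappa\le2^{-2\alpha}\vartheta$. Since $v\ge0$ and $v_{B_0}\le C$, we can choose $k_0$ independent of $\eps$ with $\theta_0\le\vartheta$ and $\exp(-2k_0)\le\vartheta$. If $\theta_i\le\vartheta2^{-2\alpha i}$, then
\[
\theta_{i+1}\le(2C_1\vartheta)^\kappa2^{-2\alpha i}\le\vartheta2^{-2\alpha(i+1)}.
\]
Thus $\theta_i<1$ for all $i$, and every $B_i$ contains points where $v\le k_0+\sum_l\delta_l$. By continuity $v(x_0)$ obeys the same bound, a contradiction.

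\emph{Step 3: superminimizers.} Suppose that $e\not\equiv0$. Since $\Omega$ is connected, there is a zero $x_0$ of $e$ in the closure of $\{e>0\}$. Take $B=B_r(x_0)$ with compact closure in $\Omega$, and a closed ball $K\subset B_{r/2\lambda}(x_0)$ on which $e>0$. Let $U$ be the component of $B\setminus K$ containing $x_0$. Let $h_1,h_2$ be the minimizers on $U$ given by (P3) for $g_1,g_2$. Since $g_1\ge-g_2$, we have
\[
0\le h_1+h_2\le e\qquad\text{on }U.
\]
Hence $h_1+h_2\equiv0$ by Steps 1 and 2. So $e\in W^{1,2}_0(U)$, and $e\mathbf1_U\in W^{1,2}(X)$.

Near $\partial U\cap B\subset K$ the function $e$ is positive and $\mathbf1_U=e\mathbf1_U/e$. Elsewhere in $B$ the function $\mathbf1_U$ is locally constant. Therefore $\mathbf1_U\in W^{1,2}_{loc}(B)$, and $|D\mathbf1_U|=0$ because it takes only two values. By the Poincar\'e inequality it is a.e.\ constant on $B_{r/2\lambda}(x_0)$. This is absurd, as it equals $1$ near $x_0$ and $0$ on $K$.

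\medskip\noindent$\mathbf{(iii)\Rightarrow(i)}$. Assume that the integral converges. We first regularize $\omega$ by putting
\[
\sqrt{\psi(s)}:=c_0\int_0^\infty\frac{\sqrt{\omega(\min\{\sqrt\tau,1\})}}{\cosh(\mu\log(s/\tau))}\,\frac{\d\tau}\tau.
\]
In the variable $\log s$ this is the convolution of a bounded non-decreasing function with an exponentially decaying kernel. The first three derivatives of the kernel are bounded by $C\mu$ times the kernel. So for small $\mu$, and then small $c_0$, the function $\psi$ is non-decreasing, is at most $1$ and satisfies \eqref{eq:slow}. Moreover $\psi(r^2)\ge c_1\omega(r)$ with $c_1>0$, and $\int_0^1\sqrt\psi\,\d s/s<\infty$ by Fubini's theorem. In particular $\psi(0+)=0$.

Give $\R^2\ni(t,c)$ the norm whose dual is $\sqrt{2H(0,\cdot)}$, with $\zeta=\xi\,\d t+p\,\d c$. This space is $2$-smooth and $\omega$-convex by Lemma \ref{le:H}, and its Laplacian is ${\rm div}\,DH(0,\d g)$. Define $a(c):=0$ for $c\le0$, and for small $c>0$ define $a(c)$ by
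\[
c=20\int_0^{a(c)}\sqrt{\psi(s)}\,\frac{\d s}s.
\]
For $c>0$ we have $\sqrt{\psi(a)}\,a'=a/20$ and $0\le\psi(a)a''\le a/400$. Since $\psi(a)\ge\psi(1)a^{\mu_0}$, we also have $a'^2=o(a)$, and $a$ is $C^1$.

Let $g_1:=t+a(c)\cos t$ on $\Omega:=\{|t|<1,\ |c|<c_2\}$, with $c_2$ small. For $c>0$ the parameter $s$ of \eqref{eq:H} at $\d g_1$ is at most $a$. By Lemma \ref{le:H} ii),
\[
{\rm div}\,DH(0,\d g_1)\le-\tfrac12a\cos t+4\sqrt{\psi(a)}\,a'+2\psi(a)a''\le a\big(-\tfrac14+\tfrac15+\tfrac1{200}\big)<0.
\]
The field $DH(0,\d g_1)$ is continuous, and constant for $c\le0$. So $g_1$ is a superminimizer on $\Omega$. The minimizer $h$ with the boundary values of $g_1$ satisfies $t\le h\le g_1$ by (P3), and $h\not\equiv t$. Then $h$ and $-t$ are minimizers whose sum is non-negative, vanishes for $c\le0$ and is not constant.
\end{proof}

\section{Some applications}\label{se:appl}
\subsection{Parallel lines in $CD(0,N)$ spaces}

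Let $X$ be a $CD(0,N)$ space and $\gamma:\R\to X$ a line, that is, an isometric embedding. We put
\[
\b^\pm(x):=\lim_{T\to\infty}\sfd(x,\gamma_{\pm T})-T,\qquad e:=\b^++\b^-.
\]
The functions $\b^\pm$ are $1$-Lipschitz, $e\ge0$, and $e=0$ on $\gamma$. A line $\ell$ is \emph{parallel} to $\gamma$ if $\b^\pm(\ell_\tau)=\b^\pm(\ell_0)\mp\tau$ for all $\tau$.

Given a $1$-Lipschitz function $g$, a \emph{descent plan} for $g$ is a Radon measure $\pi$ on the $1$-Lipschitz curves $\alpha:[0,\infty)\to X$ such that
\[
g(\alpha_\tau)=g(\alpha_0)-\tau\quad\pi\text{-a.e.},\qquad(\ev_0)_\sharp\pi=\mm,\qquad(\ev_\tau)_\sharp\pi\le\mm\quad\forall\tau\ge0.
\]
The next lemma is a Lagrangian version of the Laplacian comparison in \cite{G1}.

\begin{lemma}[Descent plans]\label{le:plan}
The functions $\b^\pm$ have descent plans $\pi^\pm$. A function $g$ which has a descent plan is a superminimizer, and $|Dg|=1$ a.e.
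\end{lemma}
\begin{proof}
Apply \eqref{eq:mcp} with $o=\gamma_T$ and $B=B_{\sqrt T}(\gamma_0)$. Reparametrize the geodesics on $[0,T]$ and keep them constant afterwards. Their speeds tend to $1$ uniformly as $T\to\infty$. Since $X$ is proper, a subsequence of these measures converges vaguely on the locally compact space of $2$-Lipschitz curves. The convergence $\sfd(\cdot,\gamma_T)-T\to\b^+$ is locally uniform, so the limit is a descent plan for $\b^+$. The same argument works for $\b^-$.

Now let $\pi$ be a descent plan for $g$. The local Lipschitz constant of $g$ is $1$ a.e., so $|Dg|=1$. Let $f\ge0$ be Lipschitz with compact support $K$, and let $K_\tau$ be the closed $\tau$-neighborhood of $K$. Since $\int f(\alpha_\tau)\,\d\pi\le\int f\,\d\mm$, we have
\[
\tau\,\mm(K_\tau)\le\int_{\{\alpha_0\in K_\tau\}}(g+f)(\alpha_0)-(g+f)(\alpha_\tau)\,\d\pi\le\tau\int_{K_{2\tau}}|D(g+f)|\,\d\mm.
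\]
Divide by $\tau$, let $\tau\downarrow0$ and use the Cauchy--Schwarz inequality. This gives $\int_K|D(g+f)|^2\,\d\mm\ge\mm(K)=\int_K|Dg|^2\,\d\mm$.
\end{proof}

Along $\pi^\pm$-a.e.\ curve $e$ is non-increasing, because one Busemann function decreases at unit speed and the other is $1$-Lipschitz. When $e\equiv0$, the following argument is the one used in \cite{O2,CM}.

\begin{proposition}[A criterion for splitting]\label{pr:crit}
Assume that $e$ is constant along $\pi^+$-a.e.\ and $\pi^-$-a.e.\ curve. Then:
\begin{itemize}
\item[a)] $\b^+$ and $\b^-$ are harmonic.
\item[b)] Every point lies on a line parallel to $\gamma$.
\item[c)] If $X$ is non-branching and $Y:=\{\b^+=0\}$, there is a homeomorphism $Y\times\R\to X$ which maps each $\{y\}\times\R$ to a parallel line and a product measure $\mm_Y\otimes\mathcal L^1$ to $\mm$.
\end{itemize}
\end{proposition}
\begin{proof}
The assumption makes $\pi^\mp$ a descent plan for $-\b^\pm$, so a) follows from Lemma \ref{le:plan}. For a.e.\ $x$, a curve of $\pi^+$ and a curve of $\pi^-$ issuing from $x$ join to form a parallel line. By the Arzel\`a--Ascoli theorem b) holds at every point.

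Let $X$ be non-branching and let $\ell$ be a parallel line with $\ell_0=x$. Any $1$-Lipschitz curve from $x$ along which $\b^+$ decreases, or increases, at unit speed forms a geodesic with one half of $\ell$. So it is the other half. Hence $\ell$ is unique and, by compactness, depends continuously on $x$. Therefore $F_\tau(x):=\ell_\tau$ is a continuous flow, and $(F_{\pm\tau})_\sharp\mm=(\ev_\tau)_\sharp\pi^\pm\le\mm$ for $\tau\ge0$. As $F_{-\tau}$ is the inverse of $F_\tau$, the flow preserves $\mm$.

The map $(y,\tau)\mapsto F_\tau(y)$ has the continuous inverse $x\mapsto(F_{\b^+(x)}(x),-\b^+(x))$. It pulls $\mm$ back to a translation invariant Radon measure, which must be a product.
\end{proof}

\subsection{The splitting theorem}

We say that $\gamma$ \emph{joins two ends} if, for some compact set $K$, the two tails of $\gamma$ lie in different components $U^+,U^-$ of $X\setminus K$.

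\begin{theorem}[Splitting without infinitesimal Hilbertianity]\label{thm:split}
Let $X$ be a $CD(0,N)$ space containing a line $\gamma$. Assume one of the following:
\begin{itemize}
\item[i)] $X$ is $2$-smooth and $\omega$-convex for a modulus satisfying \eqref{eq:dini}.
\item[ii)] $X$ is $2$-smooth and $\mm(B_R(\gamma_0))=O(R^3)$. The growth condition always holds if $N\le3$.
\item[iii)] $\gamma$ joins two ends.
\end{itemize}
Then a), b) and c) of Proposition \ref{pr:crit} hold. In case i) we also have $\b^++\b^-\equiv0$.
\end{theorem}
\begin{proof}$\ $\\
\noindent$\mathbf{(i)}$. Lemma \ref{le:plan} and Theorem \ref{thm:main} give $e\equiv0$.

\medskip\noindent$\mathbf{(ii)}$. Form $J$ with $g_1=\b^+$ and $g_2=\b^-$. The point is that a cut-off in the direction of the line costs nothing. Indeed
\[
J(\b^\pm)=1+D\b^\pm(\nabla\b^\mp)=De(\nabla\b^\mp)\ge0.
\]
By locality the function $h:=\max\{\b^+,\b^-\}$ has $J(h)\ge0$, and $h\ge|\b^+|$ since $e\ge0$. Put $\rho:=\exp(-e-h)$ and test \eqref{eq:pde} with $\chi^2\rho$, where $\chi\ge0$ is Lipschitz with compact support. We get $\int\chi^2\rho J(e)\,\d\mm\le2\int\chi\rho J(\chi)\,\d\mm$, and by \eqref{eq:coco}
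\begin{equation}\label{eq:slab}
\int\chi^2\rho\,J(e)\,\d\mm\le16L\int|D\chi|^2\exp(-|\b^+|)\,\d\mm.
\end{equation}
Let $R$ be a positive integer, and consider a slab $E:=B_R(\gamma_0)\cap\{i\le\b^+<i+1\}$. At the times $0,\dots,R-1$ the curves of $\pi^+$ starting from $E$ lie in disjoint slabs of $B_{2R}(\gamma_0)$. Each of these slabs has measure at least $\mm(E)$, so $R\,\mm(E)\le\mm(B_{2R}(\gamma_0))$. Summing over $i$,
\[
\int_{B_R(\gamma_0)}\exp(-|\b^+|)\,\d\mm\le CR^2.
\]
Now take $\chi:=\min\{1,(2-\log\sfd(\cdot,\gamma_0)/\log R)_+\}$. A sum over dyadic annuli bounds the right hand side of \eqref{eq:slab} by $C/\log R$. Hence $J(e)=0$, and $De(\nabla\b^\pm)=0$ a.e.

For $\pi^\pm$-a.e.\ $\alpha$, a.e.\ $\tau$ and all rational $\eps>0$ we then have
\[
1-\eps\,(e\circ\alpha)'(\tau)\le|D(\b^\pm+\eps e)|(\alpha_\tau)=1+o(\eps).
\]
So $e\circ\alpha$ is non-decreasing, and therefore constant.

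\medskip\noindent$\mathbf{(iii)}$. If $x\notin U^\pm$, the geodesics from $x$ to the corresponding tail cross $K$. Thus
\begin{equation}\label{eq:ends}
\b^\pm\ge\sfd(\cdot,K)-C\qquad\text{outside }U^\pm.
\end{equation}
In particular $\max\{\b^+,\b^-\}$ is proper. Fix an integer $a\ge1$. For $i\in\mathbb Z$ the numbers
\[
u_i:=\int_{\{i\le-\b^+<i+1\}}(a-e)_+\,\d\mm,\qquad w_i:=\int_{\{i\le\b^-<i+1\}}(a-e)_+\,\d\mm
\]
are then finite. Since $e$ is non-increasing along $\pi^+$,
\begin{equation}\label{eq:mono}
u_{i+l}\ge\int_{\{i\le-\b^+(\alpha_0)<i+1\}}(a-e(\alpha_l))_+\,\d\pi^+\ge u_i\qquad\forall l\in\mathbb N.
\end{equation}
Likewise $\pi^-$ shows that $(w_i)$ is non-increasing. On $\{e<a\}$ we have $-\b^+\le\b^-<-\b^++a$. Hence, for $l\ge1$,
\[
l\,u_i\le\sum_{j=i}^{i+l-1}u_j\le\sum_{j=i}^{i+l+a-1}w_j\le(l+a)w_i,\qquad
l\,w_i\le\sum_{j=i-l+1}^{i}w_j\le\sum_{j=i-l-a+1}^{i}u_j\le(l+a)u_i.
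\]
Letting $l\to\infty$ gives $u_i=w_i$, so both sequences are constant. Then \eqref{eq:mono} and its analogue for $\pi^-$ are equalities. As $a$ is arbitrary, $e$ is constant along $\pi^\pm$-a.e.\ curve.
\end{proof}

\begin{corollary}[Ends]
A $CD(0,N)$ space has at most two ends.
\end{corollary}
\begin{proof}
Let $K$ be compact and let $U^\pm$ be distinct unbounded components of $X\setminus K$. Geodesics between far points of $U^-$ and $U^+$ subconverge to a line which joins them. By Theorem \ref{thm:split} every point lies on a parallel line $\ell$. By \eqref{eq:ends} the tails of $\ell$ lie in $U^\pm$, so we may assume $\ell_0\in K$. By \eqref{eq:ends} again, $\ell_\tau\in U^+\cup U^-$ as soon as $|\tau|$ exceeds a constant independent of $\ell$. So all other components are bounded.
\end{proof}

\subsection{Sharpness on the scale of powers}

\begin{theorem}[No power is allowed]\label{thm:example}
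For every $\eps>0$ there are $N$ and a non-branching $CD(0,N)$ space which is $2$-smooth and $s^\eps$-convex, contains a line, and has the following properties. The Busemann functions of the line are not harmonic, and $\mm$-a.e.\ point lies on no line at all. The space is $\R^{k+1}\times\mathbb S^2$, with a smooth measure and a continuous Finsler structure.
\end{theorem}

We slow down the direction of the line by a superharmonic amount, as Kasue and Washio \cite{KW} do in the Riemannian setting. The resulting positive curvature pays for switching the slowdown off along a direction in which the norm degenerates.

The manifold $M:=(\R^k,\d r^2+r^2(1+r^2)^{-1/2}g_{\mathbb S^{k-1}})$ is the one used by Wei \cite{We}. With $\varrho:=1+r^2$, the warped product formulas give
\[
\sec\ge\frac1{4\varrho},\qquad g\le\Hess\varrho\le2g,\qquad|\d\varrho|^2\le4\varrho.
\]
Let $P:=\R\times M$, with $t$ the coordinate on $\R$. Let $X:=P\times\mathbb S^2$, of dimension $n=k+3$, with $\mathbb S^2$ the unit sphere. The measure $\mm$ is the volume of the product metric, and norms, Hessians and $\Ric$ without further specification refer to this metric.

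Fix $0<\nu\le\frac12\min\{\eps,\mu_0\}$ and an integer $j$ with $(j-1)\nu\ge1$. Let $z$ be the height function on $\mathbb S^2$. For $\delta\in[0,1)$ put
\[
\psi(s):=s^\nu,\qquad a:=\delta+(1-\delta)\frac{1+z}2,\qquad\eta:=\frac1k\Big(\frac a\varrho\Big)^j.
\]
Let $F_\delta$ be the Finsler structure dual to $\sqrt{2H(\eta,\zeta)}$, where $\zeta=(\xi,p)\in T^*P\times T^*\mathbb S^2$. It is reversible and complete, and it is smooth and strongly convex on $\{\eta>0\}$.

For smooth $u$ with $\d u\ne0$ put $V:=DH$ and $A:=D^2H$, evaluated at $(\eta,\d u)$. The Finsler Laplacian and the Bochner expression are
\[
\Delta u={\rm div}\,V,\qquad\Gamma_2(u)={\rm div}\big(A\,\d[H(\eta,\d u)]\big)-\d(\Delta u)(V).
\]

\begin{lemma}[Bochner inequality]\label{le:boch}
If $k$ is large in terms of $\nu$ and $j$, then for every $\delta\in[0,1)$ it holds on $\{\eta>0\}$
\begin{equation}\label{eq:boch}
\Gamma_2(u)\ge\frac{(\Delta u)^2}{4n}+\frac{\eta^{1+\nu}}\varrho|\d u|^2.
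\end{equation}
\end{lemma}
\begin{proof}
We work at a point where $\zeta=\d u$ has norm $1$. The constants $C$ depend only on $\nu$ and $j$, and not on $k$ or $\delta$.

\emph{Step 1: an identity.} Extend $u$ to a local solution of $\partial_\tau u+H(\eta,\d u)=0$, and denote by a dot the covariant derivative $\partial_\tau+\nabla_V$. Since $\partial_\tau V=-A\,\d[H(\eta,\d u)]$, we have $\Gamma_2(u)=-(\Delta u)\dot{}$. Put $U:=\Hess u$ and $w:=DH_\eta$. At fixed $\eta$ the function $H$ is invariant under parallel transport. So $\Delta u=\tr(AU)+\d\eta(w)$, and differentiating the equation gives $\dot\zeta=-H_\eta\,\d\eta$ and
\[
-\dot U=UAU+Uw\otimes\d\eta+\d\eta\otimes Uw+H_{\eta\eta}\,\d\eta\otimes\d\eta+H_\eta\Hess\eta+\langle{\rm Rm}(\cdot,V)\zeta^\sharp,\cdot\rangle.
\]
As $H$ depends only on $\eta$, $|\xi|^2$ and $|p|^2$, we have $V=(\alpha\xi,\beta p)^\sharp$ for scalars $\alpha,\beta$. Moreover $A$ equals $\alpha\,{\rm Id}_P+\beta\,{\rm Id}_{\mathbb S^2}$ plus tensor products of $\xi$ and $p$. The curvature term annihilates $\xi$ and $p$, so its trace against $A$ is $\Ric(V,V)$. Testing Lemma \ref{le:H} ii) on covectors orthogonal to $\xi$ and $p$ gives $\frac12\le\alpha\le2$ and $\frac\psi2\le\beta\le2\psi$. With $T:=A^{1/2}UA^{1/2}$ we obtain
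\begin{equation}\label{eq:gamma}
\begin{split}
\Gamma_2(u)={}&|T|_{HS}^2+\Ric(V,V)+H_\eta\tr(A\,\Hess\eta)\\
&+2\langle AUw,\d\eta\rangle-\tr(\dot AU)+H_{\eta\eta}A(\d\eta,\d\eta)-\Hess\eta(V,w)-\d\eta(\dot w).
\end{split}
\end{equation}

\emph{Step 2: the errors.} For a vector $Z$ with components $Z_M,Z_S$ along $M$ and $\mathbb S^2$ put $\|Z\|^2:=|Z_M|^2/\varrho+|Z_S|^2/a$. Since $|\d a|^2\le a$ and $|\Hess a|\le1$,
\[
|\d\eta(Z)|\le C\eta\|Z\|,\qquad|\Hess\eta(Z,Z')|\le C\eta\|Z\|\|Z'\|.
\]
Define
\[
\Lambda:=\frac1\varrho+\frac\psi a,\qquad R:=\eta\psi\Lambda+\frac\eta s\|V\|^2.
\]
Then $\|Z\|^2\le\Lambda|Z|_\psi^2$, so that $|\d\eta|_\psi\le C\eta\sqrt\Lambda$ and $|\Hess\eta|_\psi\le C\eta\Lambda$. As $\eta\le s$,
\[
\frac{\dot\eta^2}{s^2}+\frac{|\dot\zeta|_\psi^2}{s\psi}\le CR.
\]
Lemma \ref{le:H} i) now gives
\[
|w|_\psi\le C\sqrt{\psi/s},\qquad|\dot w|_\psi\le C\sqrt{R\psi/s},\qquad|H_{\eta\eta}|\le C\psi/s,\qquad|\dot A|_\psi\le C\sqrt R.
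\]
Consequently $|w|_\psi^2|\d\eta|_\psi^2\le CR$, and the last three terms of \eqref{eq:gamma} are at most $CR$ in absolute value. For the middle one of them use $\eta\|V\|\,\|w\|\le C(\eta\psi\Lambda)^{1/2}(\eta/s)^{1/2}\|V\|$.

The Hilbert--Schmidt norm of $\dot A$ needs care, because the dimension is large. By the improved bound in Lemma \ref{le:H} i), the restriction of $\dot A$ to $T^*P\times T^*P$ has norm at most $C(\psi|\dot\eta|+\sqrt{s\psi}\,|\dot\zeta|_\psi)\le C\sqrt{\eta R}$. The rest of $\dot A$ has rank at most $4$, and $n\eta\le4$. So $|A^{-1/2}\dot AA^{-1/2}|_{HS}^2\le CR$. The whole second line of \eqref{eq:gamma} is therefore at least $-\frac12|T|_{HS}^2-CR$. We also have $(\Delta u)^2\le2n|T|_{HS}^2+CR$.

\emph{Step 3: the positive terms.} For $k\ge8(j+1)$ the Laplacian of $\eta$ along $M$ satisfies
\[
\Delta_M\eta\le-j(k-4j-4)\frac\eta\varrho\le-\frac{k\eta}\varrho.
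\]
The tensor $A-\alpha\,{\rm Id}_P$ has rank at most $3$ and bounded $\psi$-norm. Hence
\[
H_\eta\tr(A\,\Hess\eta)\ge\alpha H_\eta\Delta_M\eta-C\eta\psi\Lambda\ge\frac{k\eta\psi}{8\varrho}-CR.
\]
Next, $\frac14|p|^2\psi^2\le|V_S|^2\le4s\psi^2$ gives $R\le(\eta\psi+|V_M|^2)/\varrho+5\eta\psi^2/a$. Altogether, for some $C_1=C_1(\nu,j)$,
\[
\Gamma_2(u)-\frac{(\Delta u)^2}{4n}\ge\Big(\frac k8-C_1\Big)\frac{\eta\psi+|V_M|^2}\varrho+\frac14|p|^2\psi^2-C_1\frac{\eta\psi^2}a.
\]
If $|p|^2\ge4C_1\eta/a$, the last term is absorbed by the one before it. Otherwise $s\le C\eta/a$, and by the choice of $j$
\[
\psi\le C(a^{j-1}\varrho^{-j})^\nu\le Ca/\varrho.
\]
The last term is then at most $C\eta\psi/\varrho$ in absolute value, and it is absorbed when $k$ is large. Since $\psi\ge\eta^\nu$, \eqref{eq:boch} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We take the space $(X,F_0,\mm)$. By Lemma \ref{le:H} iii) it is $2$-smooth and $s^\eps$-convex.

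\emph{Curvature.} Let $\delta>0$. The Bochner formula of \cite{OS2} reads $\Gamma_2(u)=\Ric_\infty(V)+\|\nabla^2u\|^2_{HS}$, and $\Delta u=\tr\nabla^2u-\mathbf S(V)$. Here $\nabla^2u$ is the Finsler Hessian and $\mathbf S$ is the $S$-curvature. Choose $u$ with prescribed differential and $\nabla^2u=0$ at a point. Then \eqref{eq:boch} says that $\Ric_{5n}=\Ric_\infty-\mathbf S^2/4n\ge0$. A complete smooth Finsler manifold with $\Ric_N\ge0$ is $CD(0,N)$ by \cite[Theorem 1.2]{O1}. Now $F_\delta/F_0\to1$ uniformly as $\delta\downarrow0$, and $CD(0,N)$ is stable under pointed measured Gromov--Hausdorff convergence \cite[Chapter 29]{Vi}. So $(X,F_0,\mm)$ is $CD(0,5n)$.

\emph{Non-branching.} We have $|\d\eta|^2\le C\eta\le Cs$ and $|\Hess\eta|\le C$. By Lemma \ref{le:H}, the second derivatives of the Hamiltonians on $T^*X\setminus0$ are locally bounded, uniformly in $\delta$. So for $\delta=0$ the Hamiltonian is locally $C^{1,1}$ and strictly convex on the fibers, and the Lagrangian $F_0^2/2$ is $C^1$. Geodesics satisfy the integrated Euler--Lagrange equation and thus lift to solutions of Hamilton's equations. These solutions are unique, so geodesics do not branch.

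\emph{The line.} The dual norm of $\d t$ is $(1-\eta^{1+\nu})^{1/2}$, so $t$ is $1$-Lipschitz. On $\{z=-1\}$ we have $\eta=0$ and $2H\ge|\xi|^2$, whence $F_0(\partial_t)=1$. The $t$-axes in this set are therefore lines.

\emph{No line meets $\{\eta>0\}$.} Suppose that $\ell$ is a line with $\eta(\ell_0)>0$, and let $T$ be large. By non-branching, $\ell$ is the only geodesic from $\ell_{-T}$ to $\ell_T$. So the $F_\delta$-geodesics between these points converge to it. Parametrize them by arclength on $[-T_\delta,T_\delta]$, and let $\theta$ be the Laplacian of the distance from $\ell_{-T}$ along them. By \eqref{eq:boch}, $\theta'\le-\theta^2/4n$ on $(-T_\delta,T_\delta)$, which forces $|\theta(\tau)|\le4n/(T_\delta-|\tau|)$. On the other hand, \eqref{eq:boch} gives $\theta'\le-c$ on $[-c,c]$ for small $\delta$, with $c>0$ independent of $T$. Hence $2c^2\le8n/(T-c)$, which fails for large $T$.

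\emph{The Busemann functions.} Suppose that $\b^+$ is harmonic. On $\{\eta>0\}$ the Finsler structure is smooth and strongly convex, and $H(\eta,\d\b^+)=\frac12$ a.e. Harmonic functions of such a structure are $C^1$, and smooth where their differential does not vanish \cite{GS,OS1}. So $\Gamma_2(\b^+)=0$ on $\{\eta>0\}$, contradicting \eqref{eq:boch}. The same holds for $\b^-$.
\end{proof}

\end{document}
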